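\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\EE}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cW}{\mathcal W}
\newcommand{\cA}{\mathcal A}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cK}{\mathcal K}
\newcommand{\bh}{\mathbf h}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title{Elliptic equations with log-correlated weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

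\begin{abstract}
We study equations of $p$-Laplace type whose weight is the exponential of a regularized log-correlated Gaussian field. We prove Harnack's inequality and interior H\"older estimates that are uniform as the regularization is removed. They hold in every dimension $n\ge2$, for every $1<p<\infty$, and at every strength of the disorder, including the supercritical phase of Gaussian multiplicative chaos. This carries the theorem of Fabes, Kenig and Serapioni over to the basic class of multifractal weights, for which doubling fails.
\end{abstract}

\maketitle

\section{Introduction}

A central question in regularity theory is how far the theorems of De Giorgi, Nash and Moser extend to degenerate energies $\int|\nabla v|^pw\,dx$. The corresponding equations are
\begin{equation}\label{eq:pde}
\dive\mathbf a(x,\nabla u)=0,\qquad \mathbf a(x,z)\cdot z\ge w(x)|z|^p,\quad|\mathbf a(x,z)|\le\Lambda w(x)|z|^{p-1}.
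\end{equation}
For $p=2$, Fabes, Kenig and Serapioni \cite{FKS} obtained H\"older continuity and Harnack's inequality when $w$ is a Muckenhoupt $A_2$ weight. Their theory extends to all $p$ and to all doubling weights with a $p$-Poincar\'e inequality \cite{HKM}. Behn, Diening, Ok and Rolfes \cite{BDOR} found its nonlocal counterpart for $A_p$ weights, with estimates that are stable in the local limit. Integrability conditions on $w$ and $1/w$ \cite{Tr,BS} and coarse-grained ellipticity \cite{AADKM,AAKT} give Harnack's inequality at a fixed scale, but in general no continuity.

The logarithm of a Muckenhoupt weight lies in BMO, so at a typical point it oscillates on few scales. The standard model of a multifractal medium oscillates equally on all scales. It is
\begin{equation}\label{eq:w}
w=w_N=\exp(\gamma h_{0,N}),
\end{equation}
where $h_{0,N}$ is a log-correlated Gaussian field cut off at length $2^{-N}$ and $\gamma>0$ is the disorder strength. The doubling constants of these weights blow up as $N\to\infty$. Below a critical value of $\gamma$ the normalized weights converge to a singular measure, Gaussian multiplicative chaos. Above it their mass concentrates near isolated points; see \cite{RV}.

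For $p=2$ and sufficiently small disorder, Armstrong, Bou-Rabee and Kuusi \cite{ABK} recently proved H\"older estimates uniform in the cutoff, a Liouville theorem, and a scaling limit for the associated diffusion. Their method is perturbative: at each scale the operator stays close to a multiple of the Laplacian. In the plane, where duality is available, Biskup, Ding and Goswami \cite{BDG} gave subpolynomial bounds on effective resistances for all $\gamma$, and Ding and Wang \cite{DW} proved tightness for small $\gamma$.

In this paper we treat all $n\ge2$, all $1<p<\infty$ and all $\gamma>0$. We show that, with probability arbitrarily close to one, all solutions of \eqref{eq:pde}--\eqref{eq:w} satisfy Harnack's inequality and a H\"older estimate with constants independent of $N$. The main case is strong disorder in dimension $n\ge3$, where neither perturbation nor duality applies. Unlike \cite{ABK}, we use that the field is Gaussian and isotropic, our H\"older exponent is small, and we obtain compactness of solutions but not uniqueness of their limit.

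The paper has two parts. Section~\ref{sec:poincare} proves a Poincar\'e inequality whose constant matches the capacity of an annulus (Theorem~\ref{thm:poincare}). The difficulty is that good conductors might pass each other without meeting. We join them on a hyperplane, using that the field and its mirror image have the same trace there. An entropy argument shows that the place where a conductor arrives hardly depends on the field where it starts. A variance estimate, proved in Appendix~\ref{sec:appendix}, shows that conductors which occur with small positive probability occur with high probability at an affordable price. Section~\ref{sec:regularity} then derives Harnack's inequality (Theorem~\ref{thm:harnack}), H\"older continuity (Theorem~\ref{thm:holder}) and a Liouville theorem (Corollary~\ref{cor:liouville}).

Several ideas come from earlier work. Gluing by reflection is used on exactly symmetric fractals by Barlow and Bass \cite{BB} and Bourdon and Kleiner \cite{BK}; see \cite{carpet} for a recent approach through flows. Inductions over scales closed by a variance bound appear for exponential metrics in \cite{DDDF}; see also \cite{DGZ}. The variance estimate combines Talagrand's hypercontractive argument \cite{Ta} with the averaging of Benjamini, Kalai and Schramm \cite{BKS}. The entropy pigeonhole is familiar from parallel repetition \cite{Raz}. Energy decay is used to control fine scales in \cite{ABK}. Our cutoffs, which depend on the function being cut, are modelled on Eriksson-Bique's Whitney blending \cite{EB}.

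\section{Weighted energies and a Poincar\'e inequality}\label{sec:poincare}

In this section we introduce the weights and suitable medians, and prove a Poincar\'e inequality for these medians by induction on the cutoff.

\subsection{Log-correlated weights}

Fix $n\ge2$, $1<p<\infty$, $\gamma>0$ and a radial $\cK\in C_c^\infty(B_1)$ with $\|\cK\|_2=1$. Put $q=p/(p-1)$ and $R=20n$. In this section, constants $c,C,k_0$ depend only on these data unless indicated otherwise. The symbol $\Theta_j$ denotes $\exp(Cj^{3/4})$, where $C$ may change from line to line. Note that $\sum_{j\ge l}\Theta_j2^{-cj}\le\Theta_l2^{-cl}$.

Let $\xi$ be white noise on $\R^n\times\R$, and call the last variable the \emph{layer}. Define the smooth fields
\[
h_{a,b}(x)=\int_a^b\int_{\R^n}2^{nt/2}\cK\big(2^t(x-y)\big)\,\xi(dy,dt),\qquad h_{a,b}=0\ \text{ if }b\le a.
\]
For a \emph{cutoff} $N\in\Z$ let $w=w_N$ be as in \eqref{eq:w}, and put $h_j=h_{0,\min(j,N)}$. The joint law of the fields is invariant under isometries of $\R^n$, and under dilation by $2^i$ combined with a shift of the layers by $i$.

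Adding $g\in L^2$ to $\xi$ changes $h_{j,j+1}(x)$ by at most $\|g\|_{L^2(B(x,2^{-j})\times[j,j+1])}$, and hence changes $h_{a,b}$ by at most $\sqrt{b-a}\,\|g\|$. We use Gaussian concentration and Borell's isoperimetric inequality \cite{Le}. The latter gives, for $\PP(\cA)\ge\delta$ and $\delta\le\frac12$,
\begin{equation}\label{eq:borell}
\PP\big(\xi-g\in\cA\text{ for some }g\text{ with }\|g\|\le C\sqrt{\log(1/\delta)}\big)\ge1-\delta.
\end{equation}
Probability spaces are complete. Thus events defined by the existence of a measure on paths, being analytic, are measurable and admit measurable selections.

\subsection{Energies and flows}

Functions $f$ are always continuous and in $W^{1,p}_{\rm loc}$. We write
\[
\cE(f;U)=\int_U|\nabla f|^pw\,dx,\qquad\cE_j(f;U)=\int_U|\nabla f|^pe^{\gamma h_{j,N}}dx,
\]
and omit $U=\R^n$. A \emph{flow} is a probability measure $\pi$ on rectifiable paths in a bounded set, whose expected arclength measure has a density $\rho\in L^q$. Put $\cI(\pi;U)=\int_U\rho^qw^{1-q}dx$. If $a,b$ are marked points on the paths and $|\nabla f|\rho$ vanishes outside $U$, then mollification and H\"older's inequality give
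\begin{equation}\label{eq:dual}
\int|f(a)-f(b)|\,d\pi\le\int|\nabla f|\rho\,dx\le\cE(f;U)^{1/p}\,\cI(\pi;U)^{1/q}.
\end{equation}
Shortening the paths decreases $\rho$. Conditioning on a set of paths of measure $s$ multiplies $\rho$ by at most $1/s$.

Let $u_N$ minimize $\cE$ among functions equal to $1$ on $B_n$ and to $0$ outside $B_R$, and let $\capa_N=\cE(u_N)$. The divergence of $-w|\nabla u_N|^{p-2}\nabla u_N$ is a difference of two measures of mass $\capa_N$, one on each boundary sphere. By Smirnov's theorem \cite{Sm}, such a field is a sum, without cancellation, of a divergence-free field and of paths from the first measure to the second. Hence there is a flow $\pi_N$ from $\partial B_n$ to $\partial B_R$ with
\begin{equation}\label{eq:piN}
\rho^qw^{1-q}\le\capa_N^{-q}|\nabla u_N|^pw,\qquad\cI(\pi_N)\le\capa_N^{1-q}.
\end{equation}

Let $\varepsilon=\varepsilon(n)>0$ be the small number fixed in Section~\ref{ssec:regular}. Let $\chi(t)=t^a/(1+t^a)$ with $a=\min(1,q-1)$, and define $c_N>0$ by $\EE\chi(\capa_N/c_N)=\varepsilon$.

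\begin{lemma}\label{lem:cN}
We have $\PP(\capa_N>c_N)\le2\varepsilon$, $\PP(\capa_N\ge c\,c_N)\ge\varepsilon/2$ and $c\le c_{N+1}/c_N\le C$.
\end{lemma}

\begin{proof}
The first two claims follow from $\chi(1)=\frac12$ and $\chi(t)\le\min(1,t^a)$. Condition on the layers $t\le N$, and use $u_N$ and $\pi_N$ as competitors for the weight $w_{N+1}$. By \eqref{eq:dual}, the conditional means of $\capa_{N+1}$ and $\capa_{N+1}^{1-q}$ are at most $C\capa_N$ and $C\capa_N^{1-q}$. Now $\chi$ is concave and increasing in $t$, and convex and decreasing in $t^{1-q}$. So for every $s>0$, Jensen's inequality gives
\[
\EE\chi(c\capa_{N+1}/s)\le\EE\chi(\capa_N/s)\le\EE\chi(C\capa_{N+1}/s).\qedhere
\]
\end{proof}

\subsection{Iterated medians}

At strong disorder, Lebesgue-typical points need not be well connected. We therefore replace mean values by medians that favour large weights at every scale. \emph{Median} always means the smallest median.

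Let $K\ge k_0$ be an integer, to be chosen. A \emph{vertex} is a pair $(j,x)$ with $j\ge0$ and $x\in2^{-j}\Z^n$. We define numbers $m_{j,x}f$ by downward recursion in $j$. For $z\in\R^n$, let $M^s_j(z)f$ be the unweighted median of the $m_{j,y}f$ with $|y-z|_\infty\le s2^{-j}$, and put $M_j=M_j^{j^4}$.
\begin{itemize}
\item If $j\ge N$, then $m_{j,x}f$ is the Lebesgue median of $f$ on $B(x,2^{-j})$.
\item If $j<N$, then $m_{j,x}f$ is the median of the numbers $M^{K^4}_{j+K}(y)f$, where $y\in2^{-j-K}\Z^n\cap B(x,2^{-j-1})$, with weights $\exp(\gamma h_{j,j+K-1}(y))$.
\end{itemize}
By induction, $m_{j,x}f$ depends only on $f$ in $B(x,2^{-j})$ and on the noise in $B(x,2^{1-j})\times[j,\infty)$. All these functionals $m$ are monotone, commute with continuous nondecreasing maps, and satisfy $m(-f)\le-m(f)$. Moreover, $M_j(z)f\to f(z)$ locally uniformly as $j\to\infty$.

Given an integer $P\ge1$, call $(j,x)$ \emph{good} if the following two conditions hold with $\kappa_j=2^{-j(n-p)}c_{N-j}$.
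\begin{itemize}
\item[(G1)] There is a Lipschitz function $0\le\varphi\le1$, equal to $1$ on $B(x,n2^{-j})$ and to $0$ outside $B(x,R2^{-j})$, with $\cE_j(\varphi)\le\kappa_j$.
\item[(G2)] For all $f$, and for $v=(j+1,x)$ and all $v=(j,x\pm2^{-j}e_i)$,
\[
\kappa_j|m_{j,x}f-m_vf|^p\le P\,\cE_j\big(f;B(x,R2^{-j})\big).
\]
\end{itemize}

\begin{theorem}[Poincar\'e]\label{thm:poincare}
There are $K$ and $P$ such that for every $N\in\Z$,
\begin{equation}\label{eq:PN}
\PP\big(\textup{(G2) holds at }(0,0)\big)\ge1-\varepsilon.
\end{equation}
\end{theorem}

For the rest of this section we fix $N$ and \emph{assume \eqref{eq:PN} for all smaller cutoffs}. By scaling and Lemma~\ref{lem:cN}, every vertex with $j\ge1$ is then good with probability at least $1-3\varepsilon$. It is essential that $c,C,k_0$ and $\Theta_j$ do not depend on $K$, $P$ or $N$.

\subsection{Basic estimates}\label{ssec:regular}

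For $D\subset B_R$, let $\Omega_k(D)$ be the event that the following hold within distance $\frac12$ of $D$, for all $j\ge k$.
\begin{itemize}
\item[(R1)] Every cube in $2^{-j}\Z^n$ with between $j^4$ and $20j^4$ vertices per side contains a connected set of good vertices that fills more than $1-100^{-n}$ of it.
\item[(R2)] There is no $*$-connected set of $j$ bad vertices in $2^{-j}\Z^n$. Here $*$-adjacency includes diagonal neighbours.
\item[(R3)] For integers $0\le i\le j+1$ and $|x-x'|\le j^62^{-j}$,
\[
|h_{0,i}(x)|\le C_0j,\qquad|h_{i,i+1}(x)|+|h_{0,i}(x)-h_{0,i}(x')|\le j^{3/4}.
\]
\end{itemize}
For fixed $j$, goodness has a range of dependence determined by $n$. By \cite{LSS} it dominates independent site percolation with a parameter tending to $1$ as $\varepsilon\to0$. For such parameters, a large cube of side $s$ violates (R1) with probability at most $\exp(-cs^{n-1})$ \cite{DP}. Counting connected sets shows that (R2) fails with probability at most $(C(n)\varepsilon^{c(n)})^j$. The three Gaussian variables in (R3) have variances at most $j+1$, $1$ and $C\log j$, so the Dudley and Borell--TIS bounds apply to their suprema. We can therefore fix $\varepsilon(n)$ and $C_0$ so that
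\begin{equation}\label{eq:Omega}
\PP(\Omega_k(D))\ge1-2^{-k}\qquad\text{for }k\ge k_0.
\end{equation}
Put $U_j(z)=B(z,j^52^{-j})$ and $\lambda_j(z)=\kappa_je^{\gamma h_j(z)}$. On $\Omega_k(D)$ we have $2^{-Cj}\le\lambda_j/c_N\le2^{Cj}$ in $D$ for $j\ge k$.

\begin{lemma}\label{lem:chain}
On $\Omega_k(D)$ the following hold for $j\ge k\ge k_0$ and $z\in D$.
\begin{enumerate}
\item[(a)] Any two of the numbers $M_i^s(z')f$ with $i\in\{j,j+1\}$, $j^4\le s\le2j^4$ and $|z'-z|\le j^42^{-j}$ differ by at most
\[
d_j(z):=\Theta_j\big(P\,\cE(f;U_j(z))/\lambda_j(z)\big)^{1/p}.
\]
\item[(b)] There is a Lipschitz function $0\le\varphi_{j,z}\le1$, equal to $1$ on $B(z,2^{-j})$ and supported in $U_j(z)$, with $\cE(\varphi_{j,z})\le\Theta_j\lambda_j(z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (R3), the energies $\cE$, $e^{\gamma h_j(z)}\cE_j$ and $e^{\gamma h_j(z)}\cE_{j+1}$ agree on $U_j(z)$ up to a factor $\Theta_j$.

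(a) Take the cube of half-side $4j^42^{-j}$ centred at a nearest point of $2^{-j}\Z^n$. Let $\Gamma_j$ and $\Gamma_{j+1}$ be the connected sets that (R1) provides in this cube for the two lattices. By counting, they share a point, and $\Gamma_i$ contains more than half of the vertices used in $M_i^s(z')$. So all the numbers in question lie between the extreme values of $m_vf$ on $\Gamma_j\cup\Gamma_{j+1}$. These extremes are linked by at most $Cj^{4n}$ applications of (G2).

(b) Take the vertices within distance $2n2^{-j}$ of $z$, together with all bad $*$-components that meet or are adjacent to them. By (R2) this set has at most $Cj$ elements, and all its outer $*$-neighbours are good. Let $\varphi_{j,z}$ be $1$ on the lattice cells centred in this set. Elsewhere let it be the maximum of the functions (G1) of the outer neighbours.
\end{proof}

\begin{lemma}\label{lem:cut}
Assume $\Omega_k(D)$ and $l\ge k\ge k_0$. Let $I$ be an interval of radii of concentric spheres $S_t\subset D$, and let $V$ be the $l^52^{-l}$-neighbourhood of their union. For every $f$ and $\tau>0$ there are $t\in I$ and a Lipschitz function $G\ge0$ supported in $V$ such that
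\[
|f(z)-M_l(z)f|\le G(z)+\tau\quad\text{on }S_t,\qquad\cE(G)\le\Theta_l2^{-l}|I|^{-1}P\,\cE(f;V).
\]
\end{lemma}

\begin{proof}
Let $G_j=\max_yd_j(y)\varphi_{j,y}$, where $y$ runs through a maximal $2^{-j}$-separated subset of $S_t$. By Lemma~\ref{lem:chain}, $|M_j(z)f-M_{j+1}(z)f|\le G_j(z)$ on $S_t$, and
\[
\cE(G_j)\le\Theta_jP\,\cE\big(f;\{\operatorname{dist}(\cdot,S_t)<j^52^{-j}\}\big).
\]
The right side has mean at most $\Theta_j2^{-j}|I|^{-1}P\cE(f;V)$ over $t\in I$. So for some $t$, the number $(\sum_{j\ge l}\cE(G_j)^{1/p})^p$ obeys the required bound. Let $G$ be a sufficiently long partial sum of $\sum_{j\ge l}G_j$.
\end{proof}

Let $A=\{3\le|z|\le6\}$. Call $i\in3\Z$ a \emph{regular scale} at $x$ if, in the variable $z=2^i(\cdot-x)$, the layers $t\ge i$ satisfy $\Omega_{k_1}(A)$ with cutoff $N-i$, and $h_i$ oscillates by at most $C_1$ on $A$.

\begin{lemma}\label{lem:scales}
There are constants $k_1,C_1$ such that for $k\ge k_0$, with probability at least $1-C2^{-k}$, every $x\in(n2^k)^{-1}\Z^n\cap B_R$ has at least $k/20$ regular scales in $[k/2,k]$.
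\end{lemma}

\begin{proof}
Fix $x$. There are at least $k/7$ candidates $i$. The event $\Omega_{k_1}(A)$ depends only on the noise over $\{1<|z|<8\}$, so its copies at different $i\in3\Z$ are independent. If $k_1$ is large, then by \eqref{eq:Omega} more than $k/30$ of them fail with probability at most $2^{-(n+1)k}$.

The oscillation of $h_i$ is at most $12\sum_{0\le l<i}2^{l-i}X_l$, where the variables $X_l=2^{-l}\sup_{B(x,6\cdot2^{-l})}|\nabla h_{l,l+1}|$ are i.i.d.\ with Gaussian tails. So the oscillations sum to at most $Ck$, except with probability $2^{-(n+1)k}$. Then at most $k/30$ of them exceed $C_1=30C$. A union bound over $x$ finishes the proof.
\end{proof}

The next lemma says that the layers beyond $J:=P^3$ have little effect on the energy of $u_N$. Let $\Sigma=\{n+1\le|x|\le R-1\}$ and $d\nu=\capa_N^{-1}|\nabla u_N|^pw\,dx$.

\begin{lemma}\label{lem:robust}
Let $L\ge1$ and let $P$ be large depending on $L$. With probability at least $1-C2^{-J}$,
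\[
\int_\Sigma e^{(q-1)\gamma|\phi|}\,d\nu\le C
\]
whenever $\phi$ is the change of $h_{0,N}$ caused by a shift $g$ of the layers $t>J$ with $\|g\|\le L$.
\end{lemma}

\begin{proof}
Consider a small regular scale at a point near $\Sigma$, in the rescaled variable. Apply Lemma~\ref{lem:cut} to $u_N$ with $l=k_1$ and $I=[4,5]$. By Lemma~\ref{lem:chain}(a) we control the oscillation of $M_{k_1}(z)u_N$ on $S_t$. Add to $G$ this oscillation times a maximum of functions $\varphi_{k_1,y}$ covering $S_t$. We obtain a number $m$ and a function $G\ge0$ supported in $A$ with
\[
|u_N-m|\le G+\tau\ \text{ on }S_t,\qquad\cE(G)\le CP\,\cE(u_N;A).
\]
Compare $u_N$ in $B_t$ with its truncation to $[m-G-\tau,m+G+\tau]$, and let $\tau\to0$. By minimality, $\cE(u_N;B_3)\le CP\,\cE(u_N;A)$. So each regular scale reduces the energy by a factor $1-c/P$. By Lemma~\ref{lem:scales}, with the stated probability,
\[
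\nu\big(B(x,2^{-k})\big)\le e^{-ck/P}\le e^{-ck^{2/3}}\qquad\text{for all }x\in\Sigma,\ k\ge J.
\]

Let $b_k(x)=\|g\|_{L^2(B(x,2^{-k})\times[k,k+1])}$ for $J\le k<N$. Then $|\phi|\le\sum b_k$ and $\sum b_k^2\le L^2$. The set $\{b_k>k^{-2}\}$ is covered by $CL^2k^4$ balls of radius $2^{-k}$. If $k$ is the last index with $b_k(x)>k^{-2}$, then $|\phi(x)|\le L\sqrt k+1$. If there is no such index, then $|\phi(x)|\le1$. The integral is therefore at most
\[
C+C\sum_{k\ge J}L^2k^4\exp\big(CL\sqrt k-ck^{2/3}\big),
\]
and the sum tends to $0$ as $P\to\infty$.
\end{proof}

We measure the cost of entering or leaving a flow by energies of Wolff type, cf.\ \cite{HW}. Let $N>K$ and $W=e^{\gamma h_{0,K}}$. For a probability measure $\sigma$ and $j\ge K$, put
\[
\cW_j(\sigma)=\int\bigg(\frac{\sigma(B(z,2^{-j}))}{\kappa_j\exp(\gamma h_{K,\min(j,N)}(z))}\bigg)^{q-1}d\sigma(z).
\]
The denominator equals $\lambda_j/W$. Note that $\cW_j(\sigma)$ involves only the layers $t\ge K$, and only the values of the fields on the support of $\sigma$.

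\begin{lemma}\label{lem:wolff}
Assume $\Omega_K(B_R)$. Let $\sigma$ be supported in $B_R$, and let $V$ be the $j^52^{-j}$-neighbourhood of its support.
\begin{enumerate}
\item[(a)] For every $f$ we have $\int d_j\,d\sigma\le\Theta_j\big(P\,\cE(f;V)/\inf_VW\big)^{1/p}\,\cW_j(\sigma)^{1/q}$.
\item[(b)] If $\sigma$ is the law of a marked point on the paths of a flow $\pi$, all of diameter at least $1$, then $\cW_j(\sigma)\le\Theta_j(\sup_VW)^{q-1}\cI(\pi;V)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $s(z)=\sigma(B(z,2^{-j}))$. Covering $U_j(x)$ by sets of diameter less than $2^{-j}$ gives $\int_{U_j(x)}d\sigma/s\le Cj^{5n}$. So, by Fubini's theorem, every measure $\mu$ satisfies
\begin{equation}\label{eq:cover}
\int\mu(U_j(z))\,\frac{d\sigma(z)}{s(z)}\le Cj^{5n}\mu(V).
\end{equation}
For (a), write $d_j=\Theta_j(P\cE(f;U_j)/s)^{1/p}(s/\lambda_j)^{1/p}$ and use H\"older's inequality and \eqref{eq:cover}. For (b), apply \eqref{eq:dual} to $\varphi_{j,z}$. This gives $s\le(\Theta_j\lambda_j)^{1/p}\cI(\pi;U_j)^{1/q}$, that is, $(s/\lambda_j)^{q-1}\le\Theta_j\cI(\pi;U_j)/s$. Now integrate and use \eqref{eq:cover}.
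\end{proof}

\subsection{Bridges to a hyperplane}

We use three integer parameters, chosen in this order: $K$ is large, $L>K^2$ is large depending on $K$, and $P$ is large depending on $K$ and $L$. Let $N>L$.

Let $Z$ be the median of the random variable $\sum_{y\in2^{-K}\Z^n\cap B_{1/4}}W(y)$. The logarithm of this sum is a $\gamma\sqrt K$-Lipschitz function of the noise. By Gaussian concentration and stationarity, for each fixed $x\in\Z^n$ and with probability tending to $1$ as $K\to\infty$,
\begin{equation}\label{eq:Z}
\sum_{y\in2^{-K}\Z^n\cap B_R}W(y)\le\Theta_KZ,\qquad\sum_{y\in2^{-K}\Z^n\cap B(x,1/4)}W(y)\ge Z/\Theta_K.
\end{equation}
Put
\[
\beta_j=2^{-(j-K)/2}\Big(\frac{2^{-pK}Z}{c_N}\Big)^{q-1},\quad\beta_j'=2^{-j/2}c_N^{1-q},\quad\cI^\flat(\pi)=\int\rho^qe^{(1-q)\gamma h_{L,N}}dx.
\]
The factor $2^{-pK}$ in $\beta_j$ is the gain that will close the induction.

Fix a point $y$, a hyperplane $H$ at distance $d\in[4,6]$ from $y$, and a $2^{-K^2}$-net $\cZ$ of $H\cap B(y,9n)$ with $\log\#\cZ\le CK^2$. Let $\bh$ be the family of restrictions of the fields $h_{K,j}$, $K<j\le L$, to $H\cap\overline B(y,9n)$.

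\begin{definition}
A \emph{bridge} from $y$ to $T\subset\cZ$ is a flow $\pi$ in $B(y,9n)$ whose paths start in $B(y,K^42^{-K})$ and end within distance $2^{1-K^2}$ of $T$, and which satisfies
\begin{gather}
\cW_j(\sigma)\le\Theta_j\beta_j\quad(j\ge K),\qquad\cW_j(\sigma')\le\Theta_j\beta'_j\quad(j\ge K^2),\label{eq:ends}\\
\cI^\flat(\pi)\le(P^{2/3}/c_N)^{q-1}.\label{eq:bulk}
\end{gather}
Here $\sigma$ and $\sigma'$ are the laws of the start and end points. The constant in $\Theta_j$ is the one produced by the next proof.
\end{definition}

\begin{proposition}\label{prop:bridge}
Let $\delta>0$, and let $K,L,P$ be sufficiently large as above, depending also on $\delta$. There is a probability measure $\bar\sigma$ on $\cZ$, which is a function of $\bh$ alone, with the following property. With probability at least $1-\delta$, there is a bridge from $y$ to every $T\subset\cZ$ with $\bar\sigma(T)\ge\frac12$.
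\end{proposition}

\begin{proof}
\textbf{Step 1: Seeds.} A \emph{seed} is a flow $\pi$ in $B(y,8n)$ from $B(y,(n+1)2^{-K})$ to $H$ with the following properties.
\begin{enumerate}
\item[(i)] For each integer $i\in[n,n+K^3)$ there is $t\in2^{-K}[4i,4i+1]$ such that the law $\sigma_i$ of the first point on $\partial B(y,t)$ satisfies $\cW_j(\sigma_i)\le\Theta_j\beta_j$ for all $j\ge K$.
\item[(ii)] The law of the end point satisfies $\cW_j(\sigma')\le\beta'_j$ for all $j\ge K^2$.
\item[(iii)] We have $\cI^\flat(\pi)\le(P^{1/3}/c_N)^{q-1}$, also after any shift $g$ of the layers $t>J$ with $\|g\|\le L$.
\end{enumerate}
We claim that the event $\cA$ that a seed exists satisfies
\begin{equation}\label{eq:seed}
\PP(\cA)\ge c2^{-nK}.
\end{equation}

With probability at least $\varepsilon/4$ we have $\capa_N\ge c\,c_N$, the event $\Omega_K(B_R)$, the upper bound in \eqref{eq:Z}, and the conclusion of Lemma~\ref{lem:robust}. Assume all of these. Shorten the paths of $\pi_N$ so that they lie in $\Sigma$ and cross it. For $b\in2^{-K}\Z^n\cap B_{n+3}$, let $s(b)$ be the measure of the paths meeting $B(b,n2^{-K})$, and let $e(b)=\cI(\pi_N;B(b,2K^52^{-K}))$. Then $\sum e(b)\le\Theta_Kc_N^{1-q}$. Each path meets at least $c2^K$ of the balls, so $\sum s(b)\ge c2^K$. This remains true after we discard all $b$ with $s(b)<2^{-nK}$.

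Let $X$ be the minimum of $s^{-q}W^{q-1}e$ over the remaining $b$. By H\"older's inequality,
\[
c2^K\le X^{-1/q}\sum W(b)^{1/p}e(b)^{1/q}\le X^{-1/q}(\Theta_KZ)^{1/p}(\Theta_Kc_N^{1-q})^{1/q}.
\]
Since $p(q-1)=q$, this says that $X\le\Theta_K\beta_K$.

Fix a minimizing $b$. Keep the paths that meet $B(b,n2^{-K})$, start them there, and stop them on leaving $b+[-7,7]^n$. A fraction of at least $1/(2n)$ of them leaves through one face, with outer normal $\mathbf e$. Let $\pi^b$ be the flow obtained by conditioning on these paths. For $y'\in B(b,2^{-K})$, all of them cross $H'=\{x:(x-y')\cdot\mathbf e=d\}$. We show that $\pi^b$, stopped on $H'$, is a seed for $(y',H')$ for at least half of these $y'$.

A given point lies within $j^52^{-j}$ of the sphere in (i) for a fraction of at most $2j^52^{K-j}$ of the radii $t$. So by Lemma~\ref{lem:wolff}(b) and (R3), the mean over $t$ of $\sum_{j\ge K}2^{(j-K)/2}\cW_j(\sigma_i)$ is at most
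\[
\sum_{j\ge K}\Theta_j2^{-(j-K)/2}X\le\Theta_K\beta_K.
\]
This gives (i) for every $y'$. In the same way, since $W\le2^{CK}$ and $\cI(\pi^b)\le2^{CK}c_N^{1-q}$, the mean over $y'$ of $\sum_{j\ge K^2}\cW_j(\sigma')/\beta'_j$ is at most
\[
2^{CK}\sum_{j\ge K^2}\Theta_j2^{-j/2}\le\tfrac12.
\]
This gives (ii) for half of the $y'$. Finally, \eqref{eq:piN}, (R3) and Lemma~\ref{lem:robust} bound the quantity in (iii) by $C(L)c_N^{1-q}$, which suffices for large $P$.

By invariance, a seed for $(y',H')$ exists with probability $\PP(\cA)$, for every $y'$ and $\mathbf e$. Integrating over $y'\in B_R$ and summing over the $2n$ normals proves \eqref{eq:seed}. On $\cA$ we now select a seed $\pi$ measurably, sample a path from it, and let $\zeta\in\cZ$ be a nearest net point to its end.

\textbf{Step 2: Matching the field on $H$.} The values $\bh'$ with $\PP(\cA\mid\bh=\bh')\ge\PP(\cA)/2$ form a set of probability at least $\PP(\cA)/2$. By \eqref{eq:borell} we can choose such a value $\bh'$ as a function of the actual $\bh$, so that with probability at least $1-2^{-K}$,
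\begin{equation}\label{eq:match}
|h'_{K,j}-h_{K,j}|\le C\sqrt{Kj}\quad\text{on }H\cap B(y,9n),\qquad K<j\le L.
\end{equation}
Let $\QQ$ be the law of an auxiliary copy of $(\xi,\pi,\zeta)$, conditioned to have traces $\bh'$. Define $\bar\sigma=\QQ(\zeta\in\cdot\mid\cA)$.

\textbf{Step 3: Matching the field near $y$.} For $i$ as in (i), let $\xi_i$ be the noise in the layers $[K,L]$ over the shell $\{4i-1<2^K|x-y|<4i+2\}$. Let $\omega$ be the noise in the layers $t>L$. These white noises are independent of each other and of $\bh$, so they have the same joint law under $\QQ$ as under $\PP$. Relative entropy with respect to a product measure is superadditive. Hence, for $z\in\cZ$ with $\bar\sigma(z)>0$,
\[
\sum_i\operatorname{Ent}\big(\QQ(\xi_i\in\cdot\mid\cA,\zeta=z)\,\big|\,\PP(\xi_i\in\cdot)\big)\le\log\frac1{\QQ(\cA)\bar\sigma(z)}.
\]
The $\bar\sigma$-mean of the right side is at most $CK^2$, while there are $K^3$ terms on the left. So for some $i=i(\bh)$, the $i$th term has $\bar\sigma$-mean at most $C/K$. Put $r(z,\xi_i)=\QQ(\cA,\zeta=z\mid\xi_i)/\QQ(\cA)$. Pinsker's inequality gives
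\[
\int\sum_{z\in\cZ}|r(z,\xi_i)-\bar\sigma(z)|\,d\PP(\xi_i)\le CK^{-1/2}.
\]
The actual $\xi_i$ is independent of $\bh$. So with probability at least $1-CK^{-1/2}$, the last sum is at most $\frac14$ at the actual $\xi_i$. In that case $\sum_\cZ r\le\frac54$, and $\sum_Tr\ge\frac14$ for every $T$ with $\bar\sigma(T)\ge\frac12$. For all such $T$ it follows that
\begin{equation}\label{eq:T}
\QQ\big(\cA,\ \pi(\zeta\in T)\ge\tfrac18\ \big|\ \xi_i\big)\ge\big(\tfrac14-\tfrac5{32}\big)\QQ(\cA)\ge c2^{-nK}.
\end{equation}

\textbf{Step 4: Transfer to the actual field.} Fix actual layers $[K,L]$ for which \eqref{eq:match} and \eqref{eq:T} hold, and for which $|\nabla h_{K,j}|\le4^L$ on $B(y,9n)$ for all $j\le L$. This excludes probability at most $\delta/2$. Fix $T$ with $\bar\sigma(T)\ge\frac12$. Only $\omega$ remains random.

Take an auxiliary sample in the event \eqref{eq:T}. Condition its seed on $\zeta\in T$, and start the paths on the sphere with index $i$. This increases all energies by at most a factor $8^q$. Now replace the auxiliary layers $[K,L]$ by the actual ones, keeping $\omega$. This does not change $\cI^\flat$. It does not change $\cW_j(\sigma)$ either, because on that sphere the layers $[K,L]$ enter only through $\xi_i$. By \eqref{eq:match}, it changes $\cW_j(\sigma')$ by at most a factor $\Theta_j$ for $j\ge K^2$.

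Let $\tau_z$ denote translation by $z$. If $|z|\le4^{-L}$ and we translate both the flow and $\omega$ by $z$, then $\cI^\flat$ is unchanged and each $\cW_j$ changes by a bounded factor.

We have thus found a set $\mathcal G$ of noises $\omega$, with $\PP(\mathcal G)\ge c2^{-nK}$, with the following property. For $\omega\in\mathcal G$ and $|z|\le4^{-L}$, the noise $\tau_z\omega$ admits a flow with the geometry of a bridge to $T$, which satisfies \eqref{eq:ends}, and (iii) up to a factor $8^q$. We freeze the constant in $\Theta_j$ for which this holds.

\textbf{Step 5: From positive to high probability.} Let $\mathcal C$ be the class of flows that have the geometry of a bridge to $T$ and satisfy \eqref{eq:ends} for $j\le L$. This class does not depend on $\omega$. With $\eta=(\log P)^{-2/3}$, define
\[
F(\omega)=\inf_{\pi\in\mathcal C}\max\bigg\{\sup_{j>L}\frac1{j^{3/4}}\log\max\Big(\frac{\cW_j(\sigma)}{\Theta_j\beta_j},\frac{\cW_j(\sigma')}{\Theta_j\beta_j'}\Big),\ \eta\log\frac{\cI^\flat(\pi)}{(\sqrt P/c_N)^{q-1}}\bigg\},
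\]
and let $F_1=\min(F_+,1)$. A shift $g$ of $\omega$ changes $\log\cW_j$ by at most $C\sqrt j\,\|g\|$. So, if $\phi_g$ denotes the change of $h_{L,N}$,
\begin{equation}\label{eq:lip}
|F_1(\omega+g)-F_1(\omega)|\le CL^{-1/4}\|g\|+C\eta\sup_{B(y,9n)}|\phi_g|.
\end{equation}
By the same bound on $\log\cW_j$ and by (iii), we have $F_1(\tau_z(\omega+g))\le CL^{-1/8}$ for $\omega\in\mathcal G$, $|z|\le4^{-L}$, and every shift $g$ of the layers $t>J$ with $\|g\|\le L^{1/8}$.

Let $Y$ be the conditional expectation of $F_1$ given the layers $[L,J]$, and let $\bar Y$ be the average of $Y\circ\tau_z$ over $|z|\le4^{-L}$. With probability at least $c2^{-nK}$, the layers $[L,J]$ give $\mathcal G$ conditional probability at least $c2^{-nK}\ge1/L$. In that case \eqref{eq:borell}, applied to the layers $t>J$, yields $\bar Y\le CL^{-1/8}$.

On the other hand, $Y$ inherits \eqref{eq:lip}. Since $\eta^2\log J\to0$ as $P\to\infty$, Lemma~\ref{lem:variance} for the layers $[L,\min(J,N)]$ gives
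\[
\Var\bar Y\le CL^{-1/2}+C\eta^2(L+\log J)\le CL^{-1/2}.
\]
By Chebyshev's inequality,
\[
\PP(F\ge1)\le\EE\bar Y\le CL^{-1/8}+C2^{nK/2}L^{-1/4}.
\]
If $F<1$, some flow in $\mathcal C$ satisfies \eqref{eq:ends} with $e^{j^{3/4}}\Theta_j$ in place of $\Theta_j$. It also satisfies \eqref{eq:bulk}, because $e^{1/\eta}\le P^{(q-1)/6}$. So it is a bridge. The number of sets $T$ is bounded in terms of $K$, so for large $L$ a union bound finishes the proof.
\end{proof}

\subsection{Poincar\'e inequality}

We now glue two bridges and close the induction.

\begin{proof}[Proof of Theorem~\ref{thm:poincare}]
We choose $\delta$ small depending on $n$, and then $K,L,P$ as above.

If $N\le L$, each number in (G2) at $(0,0)$ is the Lebesgue median of $f$ on some ball in $B_2$ of radius at least $2^{-L-K}$. Only finitely many laws of $w_N$ occur. So the classical Poincar\'e inequality gives \eqref{eq:PN} once $P$ is large.

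Let $N>L$, and assume \eqref{eq:PN} for smaller cutoffs. Let $v$ be one of the $2n+2$ vertices $(0,0)$, $(0,\pm e_i)$, $(1,0)$, and let $v^*=(0,10e_1)$. By homogeneity it suffices to show that, with probability at least $1-\varepsilon/(2n+2)$,
\begin{equation}\label{eq:goal}
|m_vf-m_{v^*}f|\le\tfrac12\qquad\text{whenever }P\,\cE(f;B_R)=c_N.
\end{equation}

By definition, $m_vf$ is the median of certain numbers $M(y)f$ with respect to a probability measure $\mu$ on lattice points $y$. Here $M(y)$ is $M_K(y)$ or $M^{K^4}_{K+1}(y)$. Define $\mu^*$ and $M(y^*)$ likewise for $v^*$. By \eqref{eq:Omega} and \eqref{eq:Z}, except with probability $\delta$ we have $\Omega_K(B_R)$ and
\begin{equation}\label{eq:mu}
\mu\le\Theta_KW/Z,\qquad\mu^*\le\Theta_KW/Z.
\end{equation}

For a pair $(y,y^*)$, let $H$ be the bisecting hyperplane. Its distance from $y$ lies in $[4,6]$. Apply Proposition~\ref{prop:bridge} to $\xi$ and to the reflection of $\xi$ in $H$. Both noises have the same $\bh$, and hence the same $\bar\sigma$. So with probability at least $1-2\delta$, there are bridges from both $y$ and $y^*$ to every $T$ with $\bar\sigma(T)\ge\frac12$. In that case call the pair \emph{linked}. This event depends only on the layers $t\ge K$, whereas $\mu$ and $\mu^*$ depend only on the layers $t\le K$. By Markov's inequality, except with probability $40\delta$, the linked pairs have $\mu\otimes\mu^*$-measure at least $\frac{19}{20}$.

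Assume these events, and let $f$ be as in \eqref{eq:goal}. Consider a bridge from $y$ to $T$. Telescoping over $j\ge K$ with Lemmas~\ref{lem:chain}(a) and~\ref{lem:wolff}(a), we get
\[
\int|f-M(y)f|\,d\sigma\le\Delta(y):=\Theta_K2^{-K}\bigg(\frac Z{W(y)}\,\frac{\cE(f;B(y,2K^52^{-K}))}{\cE(f;B_R)}\bigg)^{1/p}.
\]
Let $z_T$ be a point of $T$ nearest to $z$. In the same way,
\[
\int|f(z)-M_{K^2}(z_T)f|\,d\sigma'(z)\le2^{CK}\sum_{j\ge K^2}\Theta_j2^{-j/(2q)}\le2^{-K}.
\]
By \eqref{eq:dual}, \eqref{eq:bulk} and (R3),
\[
\Big|\int f\,d\sigma-\int f\,d\sigma'\Big|\le C(L)P^{-1/(3p)}\le2^{-K}.
\]

For a linked pair, let $m$ be the $\bar\sigma$-median of $z\mapsto M_{K^2}(z)f$. Both $\{z\in\cZ:M_{K^2}(z)f\ge m\}$ and $\{z\in\cZ:M_{K^2}(z)f\le m\}$ are admissible choices of $T$. The three estimates therefore give $|M(y)f-m|\le\Delta(y)+2^{1-K}$, and the same holds for $y^*$. Thus
\[
|M(y)f-M(y^*)f|\le\Delta(y)+\Delta(y^*)+2^{2-K}.
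\]
By \eqref{eq:mu}, $\Delta^p$ has mean at most $\Theta_K2^{-pK}$ under $\mu$ and under $\mu^*$. So for large $K$, the right side is at most $\frac12$ on a set of linked pairs of measure greater than $\frac34$. This set meets $\{M(y)f\ge m_vf,\ M(y^*)f\le m_{v^*}f\}$, which has measure at least $\frac14$. It also meets the set with both inequalities reversed. This proves \eqref{eq:goal}.
\end{proof}

\section{Regularity theory for log-correlated weights}\label{sec:regularity}

We now fix $K$ and $P$ as in Theorem~\ref{thm:poincare}, so that the results of Section~\ref{ssec:regular} hold for every $N$. Constants may also depend on $\Lambda$, but never on $N$.

\subsection{Degenerate problems}

We use a notion of solution that covers all equations \eqref{eq:pde} at once.

\begin{definition}
A continuous function $u\in W^{1,p}_{\rm loc}(U)$ is a \emph{weak subsolution} if there is a measurable vector field $\mathbf F$ with
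\[
\mathbf F\cdot\nabla u\ge w|\nabla u|^p,\qquad|\mathbf F|\le\Lambda w|\nabla u|^{p-1},\qquad\dive\mathbf F\ge0\ \text{ in }\mathcal D'(U).
\]
It is a \emph{weak solution} if $\dive\mathbf F=0$.
\end{definition}

For fixed $N$ the weight is smooth and positive. So $W^{1,p}_{\rm loc}$ solutions of \eqref{eq:pde} are continuous by the classical theory, and they obey the maximum principle. The main results are the following.

\begin{theorem}[Harnack's inequality]\label{thm:harnack}
Let $n\ge2$, $1<p<\infty$, $\gamma>0$, $\Lambda\ge1$ and $\delta>0$. There is $C=C(n,p,\gamma,\cK,\Lambda,\delta)$ such that for every $N$, with probability at least $1-\delta$, all nonnegative weak solutions in $B_1$ satisfy
\[
\sup_{B_{1/2}}u\le C\inf_{B_{1/2}}u.
\]
\end{theorem}

\begin{theorem}[H\"older continuity]\label{thm:holder}
Let $n\ge2$, $1<p<\infty$, $\gamma>0$ and $\Lambda\ge1$. There are $\alpha\in(0,1)$ and $C$, depending only on $n,p,\gamma,\cK,\Lambda$, and random variables $X_N$ with $\sup_N\PP(X_N>t)\le C/t$, such that all weak solutions in $B_1$ satisfy
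\[
[u]_{C^\alpha(B_{1/2})}\le X_N\osc_{B_1}u.
\]
\end{theorem}

We also obtain a Liouville theorem for the large-scale version of the weight. For $p=2$ and weak disorder, compare \cite[Theorem C]{ABK}.

\begin{corollary}[Liouville]\label{cor:liouville}
Let $w(x)=\exp\big(\gamma\sum_{l<0}(h_{l,l+1}(x)-h_{l,l+1}(0))\big)$ with any $\gamma>0$. Almost surely, every weak solution in $\R^n$ that is bounded below, or is $o(|x|^\alpha)$ at infinity, is constant.
\end{corollary}

\subsection{Local boundedness}

In this subsection and the next we work on $\Omega_k(B_1)$ for a fixed $k\ge k_0$, and constants may depend on $k$. The arguments are deterministic and apply equally to any other unit ball in $B_R$. Since $\Omega_k$ increases with $k$, we may take $k$ as large as we need.

Applying Lemma~\ref{lem:chain}(a) along a segment gives a constant $C_2$ such that
\begin{equation}\label{eq:crude}
|M_j(z)f-M_j(0)f|+|M_{j+1}(0)f-M_j(0)f|\le2^{C_2j}\big(\cE(f;B_r)/c_N\big)^{1/p}
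\end{equation}
for $j\ge k$, $\frac12\le r\le1$ and $|z|\le r-j^52^{-j}$.

We set up an iteration of De Giorgi type. Let $l\ge k$ and $r\ge\frac12$, put $r_j=r+3\sum_{i\ge j}2^{-i/4}$, and assume $r_l<1$. Given a function $v$ and numbers $\tau>0$, $b\ge0$, put $t_l=M_l(0)v$ and
\begin{equation}\label{eq:levels}
e_j=\frac{\cE((v-t_j)_+;B_{r_j})}{c_N},\qquad s_j=t_j+2^{C_2j}e_j^{1/p}+\tau2^{-j},\qquad t_{j+1}=s_j+b.
\end{equation}

\begin{lemma}\label{lem:step}
For all $j\ge l$ we have $M_j(0)v\le t_j$. Moreover, there are $\varrho_j\in(r_{j+1},r_j)$ and a Lipschitz function $G_j\ge0$, vanishing on $B_{r_{j+1}}$, with
\[
v\le s_j+G_j\ \text{ on }\partial B_{\varrho_j},\qquad\cE(G_j)\le2^{-j/2}c_Ne_j.
\]
\end{lemma}

\begin{proof}
Suppose that $M_j(0)v\le t_j$, and let $f=(v-t_j)_+$. Medians commute with truncation, so $M_j(0)f=0$. Then \eqref{eq:crude} gives $M_{j+1}(0)v\le t_{j+1}$, and also $M_j(z)f\le2^{C_2j}e_j^{1/p}$ for $|z|\le r_j-j^52^{-j}$. Now apply Lemma~\ref{lem:cut} to $f$ at depth $j$, with $I$ the middle third of $[r_{j+1},r_j]$ and with error $\tau2^{-j}$. The energy bound follows because $\Theta_j2^{-3j/4}P\le2^{-j/2}$ for large $k$.
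\end{proof}

Below we use the test functions $\psi_j=(v-s_j-G_j)_+\mathbf 1_{B_{\varrho_j}}$.

\begin{proposition}\label{prop:bounded}
If $v$ is a weak subsolution in $B_1$ and $\frac12\le r<r'<1$, then
\[
\sup_{B_r}v\le M_k(0)v+C(r'-r)^{-C}\big(\cE(v;B_{r'})/c_N\big)^{1/p}.
\]
\end{proposition}

\begin{proof}
Let $l\ge k$ be minimal with $r_l\le r'$, so that $2^l\le C(r'-r)^{-4}$. Use \eqref{eq:levels} with $b=0$. Testing with $\psi_j$ gives $\cE(v;\{\psi_j>0\})\le\Lambda^p\cE(G_j)$, and hence $e_{j+1}\le\Lambda^p2^{-j/2}e_j$. Thus $e_j\to0$ faster than exponentially, and
\[
t_\infty:=\lim t_j\le t_l+C2^{C_2l}e_l^{1/p}+\tau.
\]
The function $(v-t_\infty)_+$ has no energy in $B_r$, and $v(0)=\lim M_j(0)v\le t_\infty$. So $v\le t_\infty$ in $B_r$. Finally, estimate $t_l-M_k(0)v$ by \eqref{eq:crude} and let $\tau\to0$.
\end{proof}

\subsection{Harnack's inequality}

We combine local boundedness with a logarithmic estimate.

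\begin{proof}[Proof of Theorem~\ref{thm:harnack}]
Choose $k$ with $2^{-k}\le\delta$ and work on $\Omega_k(B_1)$. After adding a small constant and normalizing, we may assume $u>0$ and $M_k(0)u=1$. Let $v=\log u$. Testing with $\psi^pu^{1-p}$ gives
\begin{equation}\label{eq:log}
\int\psi^p|\nabla v|^pw\,dx\le(p\Lambda)^p\cE(\psi)
\end{equation}
for all $\psi\ge0$ with compact support in $B_1$. Taking for $\psi$ a maximum of functions $\varphi_{k,z}$, we get $\cE(v;B_{7/8})\le Cc_N$. The function $-v$ is a weak subsolution with field $-u^{1-p}\mathbf F$, and $M_k(0)(-v)\le0$. So Proposition~\ref{prop:bounded} gives $\inf_{B_{1/2}}u\ge c$.

For the upper bound, use \eqref{eq:levels} for $v$ with $r=\frac34$, $l=k$, $\tau=1$ and a large $b$. We may assume $r_k\le\frac78$. We have $\cE(\psi_j)\le Cc_Ne_j$, and $\psi_j\ge b$ on $B_{r_{j+1}}\cap\{v>t_{j+1}\}$. Hence \eqref{eq:log} gives $e_{j+1}\le Cb^{-p}e_j$. Fix $b$ so that this factor is at most $2^{-p(C_2+1)}$. Then $t_j\le Cj$ and $e_j\le C2^{-j}$. Consequently, for some $\theta\in(0,1)$,
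\[
\int_{B_{3/4}}u^\theta|\nabla v|^pw\,dx\le Cc_N.
\]
With $S(r)=\sup_{B_r}u$, this implies $\cE(u;B_r)\le Cc_NS(r)^{p-\theta}$ for $r\le\frac34$. By Proposition~\ref{prop:bounded} and Young's inequality,
\[
S(r)\le1+C(r'-r)^{-C}S(r')^{1-\theta/p}\le\tfrac12S(r')+C'(r'-r)^{-C'}
\]
for $\frac12\le r<r'\le\frac34$. Since $S(\frac34)$ is finite, the usual iteration \cite[Lemma 6.1]{Gi} yields $S(\frac12)\le C$.
\end{proof}

\subsection{H\"older continuity}

Harnack's inequality need not hold with one constant on all small balls. The regular scales are enough.

\begin{proof}[Proof of Theorem~\ref{thm:holder}]
Consider a regular scale $i$ at $x$, in the rescaled variable. Up to a constant factor and a factor $e^{\gamma C_1}$, the weight on $A$ is the rescaled weight with cutoff $N-i$. So the preceding proof applies in every unit ball centred on $\partial B_{9/2}$, with $\Lambda e^{\gamma C_1}$ in place of $\Lambda$. This sphere is connected. Hence every nonnegative solution in $B_6$ satisfies
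\begin{equation}\label{eq:sphere}
\sup_{\partial B_{9/2}}u\le C_3\inf_{\partial B_{9/2}}u.
\end{equation}
Applying this to $u-\inf_{B_6}u$ and using the maximum principle gives $\osc_{B_3}u\le(1-1/C_3)\osc_{B_6}u$ for every solution $u$.

Let $k_*$ be the least integer, at least $\max(k_0,20)$, such that the conclusion of Lemma~\ref{lem:scales} holds for all $k\ge k_*$. Then $\PP(k_*>k)\le C2^{-k}$. For $k\ge k_*$ and $z\in B_{1/2}$, we use the regular scales at the nearest point of $(n2^k)^{-1}\Z^n$ and obtain
\[
\osc_{B(z,2^{-k})}u\le(1-1/C_3)^{k/20}\osc_{B_1}u\le2^{-\alpha k}\osc_{B_1}u
\]
for some $\alpha\in(0,1)$. The theorem follows with $X_N=C2^{\alpha k_*}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:liouville}]
Define regular scales $i<0$ at the origin as before, with $N=0$ and with $h_i$ replaced by $\sum_{l<i}(h_{l,l+1}-h_{l,l+1}(0))$. The proof of Lemma~\ref{lem:scales} applies with the convergent sum $\sum_{l<i}2^{l-i}X_l$. So almost surely, for all large $k$, there are at least $k/20$ regular scales in $[-k,-k/2]$. As above,
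\[
\osc_{B(0,2^{k/2})}u\le2^{-\alpha k}\osc_{B(0,6\cdot2^k)}u,
\]
which settles the case $u=o(|x|^\alpha)$. If $u$ is bounded below, apply \eqref{eq:sphere} and the maximum principle to $u-\inf u$ along regular scales $i\to-\infty$.
\end{proof}

\appendix
\section{A variance estimate}\label{sec:appendix}

Let $\omega$ be white noise on $\R^n\times[L,J]$, where $1\le L<J$. For $g\in L^2$ let $\phi_g$ be the change of $h_{L,J}$ caused by the shift $g$. The Gaussian Poincar\'e inequality would give the next estimate with $J$ in place of $\log J$. The improvement follows the method of \cite{Ta,BKS}.

\begin{lemma}\label{lem:variance}
Let $B$ be a closed ball, and let $Y$ be bounded and measurable with
\[
|Y(\omega+g)-Y(\omega)|\le a\|g\|+\eta\sup_B|\phi_g|\qquad\text{for all }g\in L^2.
\]
Then the average $\bar Y$ of $Y\circ\tau_z$ over $|z|\le4^{-L}$ satisfies $\Var\bar Y\le2a^2+C\eta^2(L+\log J)$.
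\end{lemma}

\begin{proof}
Since $Y$ is Lipschitz along $L^2$, it has a Malliavin gradient $DY$, and almost surely $\langle DY,g\rangle\le a\|g\|+\eta\sup_B|\phi_g|$ for all $g$; see \cite[Chapter 5]{Bo}. For a signed measure $\mu$ put $\mu^\sharp(x,t)=\int2^{nt/2}\cK(2^t(z-x))\,d\mu(z)$, so that $\langle\mu^\sharp,g\rangle=\int\phi_g\,d\mu$. By the Hahn--Banach theorem, $DY=V+\mu^\sharp$ with $\|V\|\le a$ and with $\mu$ a measure on $B$ of total variation at most $\eta$. These measures form a weak$^*$ compact metrizable set, so $\mu$ can be chosen measurably.

Averaging over translations gives $D\bar Y=\bar V+\bar\mu^\sharp$ with $\|\bar V\|\le a$ and $|\bar\mu|(\R^n)\le\eta$. By stationarity, $\EE|\bar\mu|(B(x,r))\le\eta(4^Lr)^n$. So $X=X(x,t)=|\bar\mu|(B(x,2^{-t}))$ satisfies
\[
|\bar\mu^\sharp|\le C2^{nt/2}X,\quad X\le\eta,\quad\EE X\le\eta2^{-n(t-2L)_+},\quad\int2^{nt}X\,dx\le C\eta.
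\]
Let $T_s$ be the Ornstein--Uhlenbeck semigroup and put $u=e^{-2s}$. Nelson's hypercontractive inequality gives
\[
\EE(T_sX)^2\le(\EE X^{1+u})^{\frac2{1+u}}\le\eta^2\Big(\frac{\EE X}\eta\Big)^{\frac2{1+u}}\le\eta\,2^{-n(t-2L)_+(1-u)/2}\,\EE X.
\]
We insert this into the identity $\Var\bar Y=2\int_0^\infty e^{-2s}\EE\|T_sD\bar Y\|^2ds$ and obtain
\[
\Var\bar Y\le2a^2+C\eta^2\int_L^J\int_0^12^{-n(t-2L)_+(1-u)/2}\,du\,dt\le2a^2+C\eta^2(L+\log J).\qedhere
\]
\end{proof}

\end{document}
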